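\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Oin}{\Omega_{\mathrm{in}}}
\newcommand{\Oout}{\Omega_{\mathrm{out}}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Amp}{\mathcal{A}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[An inverse problem for the nonlinear Schr\"odinger equation]{An Inverse Problem for the Nonlinear Schr\"odinger Equation on an Evolving Manifold}
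\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an inverse problem for the Schr\"odinger equation with a cubic, or higher odd power, nonlinearity on an unknown manifold of dimension $n\ge2$. The Riemannian metric, the electromagnetic potentials and the coefficient of the nonlinearity may all depend on time. During an arbitrarily short time, sources are placed in one known open set and the solutions are observed in another. These sets can be arbitrarily small, and they may be disjoint. We prove that such measurements determine the whole manifold and all the coefficients during that time, up to the natural gauge. The manifold may be closed, or noncompact with bounded geometry, and nothing is assumed about its geodesic flow. The corresponding statement for the linear equation is false. In the proof, wave packets are made to collide at a chosen point. For the cubic equation a collision of three packets cannot in general send a wave back to the observer, and we show that a collision of five can.
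\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks how much of a medium can be found from local experiments on a system that obeys the nonlinear Schr\"odinger equation. The equation describes weakly nonlinear dispersive waves in several parts of physics. In the theory of Bose--Einstein condensates it is the Gross--Pitaevskii equation, and its coefficients encode the effective mass, the trap and the scattering length. In nonlinear optics it governs a beam in a Kerr medium. In both cases the dispersion is described by a Riemannian metric, which may vary with the evolution variable. Our aim is to recover this metric, the underlying manifold and the other coefficients from measurements that are confined to a small region of space and time.

Let $M$ be a connected smooth manifold without boundary, of dimension $n\geq 2$, and let $T>0$. Without self-interaction, a wave function $u$ on $[0,T]\times M$ satisfies $Pu=0$, where
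\begin{equation}\label{eq:P}
P=i\p_t+\tfrac12\Delta_{g(t)}+iY+V .
\end{equation}
Here $g(t)$ is a Riemannian metric on $M$, $Y=Y(t)$ is a real vector field acting as a derivation, and $V$ is a complex valued function. The magnetic Schr\"odinger operator with vector potential $Y^\flat$ is of this form. Self-interaction is described by a real function $\beta$ and an integer $k\ge1$, which is fixed throughout. A source $f$ then produces the solution of the \emph{nonlinear Schr\"odinger equation}
\begin{equation}\label{eq:NLS}
\begin{split}
Pu&=\beta|u|^{2k}u+f\quad\text{on }(0,T)\times M,\\
u|_{t=0}&=0 .
\end{split}
\end{equation}
The cubic case $k=1$ is the one that matters most in applications. It is also the hardest one for the inverse problem.

\begin{definition}[Admissible models]\label{def:model}
We call $(M,g,Y,V,\beta)$ an \emph{admissible model} if
\begin{enumerate}
\item the coefficients $g,Y,V,\beta$ are smooth on $[0,T]\times M$, and $\beta$ vanishes nowhere;
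\item $M$ has a Riemannian metric of bounded geometry with respect to which $g$, $g^{-1}$, $Y$, $V$, $\beta$ and all their derivatives in $t$ and $x$ are bounded.
\end{enumerate}
\end{definition}

Condition (2) is automatic on a closed manifold. We use it only to solve the forward problem and to know that each $g(t)$ is complete. Fix an even integer $m>n/2$ and put $X=C([0,T];H^m(M))$. The following standard result is proved in Appendix \ref{app:exist}.

\begin{theorem}\label{thm:forward}
For an admissible model there is a neighbourhood $B$ of the origin in $X$ such that \eqref{eq:NLS} has a unique solution $u[f]\in X$ for every $f\in B$. The map $f\mapsto u[f]$ is real analytic.
\end{theorem}

Let $\Oin,\Oout\subset M$ be nonempty open sets. The measurements are described by the \emph{source-to-solution map}
\[
\Lambda(f)=u[f]\big|_{(0,T)\times\Oout},
\]
which is defined for those $f\in B$ that have compact support in $(0,T)\times\Oin$. In our main theorem, and everywhere below, objects that belong to the second model carry a tilde.

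\begin{theorem}\label{thm:main}
Let $(M,g,Y,V,\beta)$ and $(\wt M,\wt g,\wt Y,\wt V,\wt\beta)$ be admissible models of dimension $n\geq2$. Suppose that $\Omega=\Oin\cup\Oout$ is a common open subset of $M$ and $\wt M$, and that the coefficients of the two models agree on $(0,T)\times\Omega$. Suppose also that
\[
\Lambda(f)=\wt\Lambda(f)\qquad\text{for all sufficiently small sources }f.
\]
Then there are a diffeomorphism $\Phi:(0,T)\times M\to(0,T)\times\wt M$ of the form $\Phi(t,x)=(t,\Phi_t(x))$ and a smooth function $\vartheta:(0,T)\times M\to\{z\in\C:|z|=1\}$, with $\Phi=\mathrm{Id}$ and $\vartheta=1$ on $(0,T)\times\Omega$, such that
\begin{equation}\label{eq:gauge}
g(t)=\Phi_t^*\,\wt g(t),\qquad \beta=\Phi^*\wt\beta,\qquad
P\big(\vartheta^{-1}\Phi^*u\big)=\vartheta^{-1}\Phi^*\big(\wt Pu\big)
\end{equation}
for all $t\in(0,T)$ and all smooth $u$.
\end{theorem}

The last identity determines $Y$ and $V$ from $\wt Y$ and $\wt V$. A pair $(\Phi,\vartheta)$ as above takes solutions of one equation to solutions of the other and changes nothing over $\Omega$, so this ambiguity cannot be removed. If sources and observations share the same set, less data are needed. In particular, it is enough to observe the particle density $|u|^2$.

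\begin{corollary}\label{cor:same}
Let $\Oin=\Oout$. Then Theorem \ref{thm:main} remains true after either one of the following changes:
\begin{enumerate}
\item the assumption that the coefficients agree on $(0,T)\times\Omega$ is omitted;
\item the assumption $\Lambda(f)=\wt\Lambda(f)$ is replaced by $|\Lambda(f)|=|\wt\Lambda(f)|$.
\end{enumerate}
\end{corollary}

The assumption on $\beta$ is essential. For $\beta\equiv0$, Theorem \ref{thm:main} already fails for time independent potentials on Euclidean space. We give an example in Appendix \ref{app:linear}.

The linear Schr\"odinger equation has a well developed inverse theory. If the coefficients do not depend on time, boundary measurements are equivalent to boundary spectral data \cite{KKLM}, and these determine the manifold by the boundary control method of Belishev and Kurylev \cite{BK}. For disjoint sources and receivers, Lassas and Oksanen \cite{LO} solved the analogous problem for the wave equation under an additional spectral condition. The boundary control method does not apply to general time dependent coefficients. Time dependent electromagnetic potentials have been recovered from data on the whole outer boundary by Eskin \cite{Eskin} in Euclidean domains, and by Kian and Tetlow \cite{KT} on simple manifolds. In both works the metric is known.

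For the nonlinear equation, the closest earlier work is that of Lassas, Oksanen, Sahoo, Salo and Tetlow \cite{LOSST}. They determine $V(t,x)$ and $\beta(t,x)$ for quadratic and cubic nonlinearities on a known, time independent geometry, with sources and observations in a neighbourhood of the entire boundary. Partial boundary data in Euclidean domains were studied by Lai, Lu and Zhou \cite{LLZ} and by Lai, Uhlmann and Yan \cite{LUY}. To our knowledge, it has been open whether local measurements for \eqref{eq:NLS} determine a time dependent metric. Theorem \ref{thm:main} appears to be new even if $M=\R^n$ is Euclidean, $\Oin=\Oout$ is a ball, and only $V(t,x)$ is unknown.

For hyperbolic equations the corresponding question was answered by Kurylev, Lassas and Uhlmann \cite{KLU}, who introduced the higher order linearization method. It has since been applied to many systems, among them the Einstein equations \cite{KLOU} and the compressible Euler equations \cite{UYZ}. Our starting point is the work of Balehowsky, Kujanp\"a\"a, Lassas and Liimatainen \cite{BKLL} on the relativistic Boltzmann equation. They send massive particles along geodesics, use their collision as a point source, and build the isometry by matching the collision points in two spacetimes. We carry this idea over to a dispersive equation, with wave packets in the role of the particles.

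We borrow from other works as well. Feizmohammadi, Lassas and Oksanen \cite{FLO} tested interacting Gaussian beams against a backward beam in order to treat disjoint sets for wave equations. The recovery of first order terms from integrals along broken rays follows \cite{CLOP}, and the use of the subprincipal amplitude for the potential follows \cite{FO}. The relation between resonant amplitudes and integrability, which guided Section \ref{sec:backscatter}, is due to Zakharov and Schulman \cite{ZS}.

\subsection{Theorem \ref{thm:main} proof summary}
A wave packet of wavelength $h$ crosses a unit distance in a time of order $h$. On that time scale the metric is frozen at some instant $t_0$, and the packet moves like a particle along a geodesic of $g(t_0)$. We can choose its speed and its time of departure. Given $x\in M$, we launch several packets from $\Oin$ so that they reach $x$ simultaneously, and we look in $\Oout$ for the wave that their collision emits.

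In \cite{BKLL} the collision kernel is assumed to produce light in every direction. Here the emitted wave is constrained by conservation of momentum and energy. For the cubic equation, three packets with velocities $\xi_1,\xi_2,\xi_3$ emit a wave with velocity $\zeta=\xi_1+\xi_2-\xi_3$ only if
\[
(\xi_1-\zeta)\cdot(\xi_2-\zeta)=0 .
\]
If $\Oin=\Oout$ is a small Euclidean ball far from $x$, then $\xi_1,\xi_2$ and $-\zeta$ would have to lie in a narrow cone, and this is impossible. We therefore collide five packets and use the fifth order linearization. The conservation laws now allow an emitted wave in every direction, even if the incoming directions are nearly equal. Its strength is a sum $\Amp$ of nine rational functions of the velocities. The sum vanishes when all velocities are parallel, in agreement with the integrability of the one dimensional equation. We show that for $n\ge2$ it is nonzero for almost every collision.

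Next we repeat the experiment in $\wt M$, where the same signal has to be seen. This forces the outgoing packet to meet two of the incoming ones in $\wt M$. By varying the speeds we exclude such meetings at all times except the intended one. It follows that two geodesic segments, starting from $\Oin$ and from $\Oout$, have a common endpoint in $M$ exactly when they have one in $\wt M$. This gives the isometry $\Phi_{t_0}$. The leading term of the signal then determines $\beta$ and $Y$, and the next term determines $V$.

\textbf{Paper outline.} Section \ref{sec:prelim} fixes the notation and recalls Gaussian wave packets. In Section \ref{sec:models} we describe how packets are sent and received, and we linearize the source-to-solution map. Section \ref{sec:interaction} computes the signal that a collision produces and shows that there are enough collisions with a nonzero signal. Section \ref{sec:proof} proves Theorem \ref{thm:main} in four steps:
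\begin{enumerate}
\item the data determine which geodesic segments have a common endpoint;
\item this relation determines the manifold and the metric;
\item the leading term of the signal determines $\beta$ and $Y$;
\item the next term determines $V$.
\end{enumerate}
That section ends with the proof of Corollary \ref{cor:same}. The appendices contain the linear counterexample and the forward theory.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We fix $t_0\in(0,T)$ and $L>0$, and for small $h>0$ we introduce the fast time $s$ by
\[
t=t_0+hs,\qquad s\in[-L,L].
\]
We call this time interval the \emph{window}. Geodesics, distances, gradients and inner products refer to $g(t_0)$ unless we say otherwise, and inner products are extended complex bilinearly. Geodesics are nonconstant and defined on all of $\R$, but they need not have unit speed.

A family of functions indexed by $h$ is \emph{tempered} if the supremum of its $H^m(M)$ norm over the window is $O(h^{-N})$ for some $N$. It is \emph{negligible} if this supremum is $O(h^N)$ for every $N$. We write $u\equiv v$ if $u-v$ is negligible. Since $H^m(M)$ is an algebra, products of tempered families are tempered, and they are negligible as soon as one factor is.

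Spacetime integrals are taken with respect to $dt\,d\mathrm{vol}_{g(t)}$. The formal adjoint $P^*$ then has the form \eqref{eq:P} with the same $g$ and $Y$. Its potential is $\ol V$ plus a function that depends only on $g$ and $Y$.

For any complex valued smooth functions $\varphi(s,y)$ and $a(s,y)$, $y\in M$, Taylor expansion of the coefficients in $h$ gives
\begin{equation}\label{eq:conj}
h^2P\big(e^{i\varphi/h}a\big)=e^{i\varphi/h}\big(-E_\varphi a+ih\LL_\varphi a+h^2\mathcal R_{\varphi,h}a\big),
\end{equation}
where
\begin{equation}\label{eq:EL}
E_\varphi=\p_s\varphi+\tfrac12\nabla\varphi\cdot\nabla\varphi,\qquad
\LL_\varphi=\p_s+\nabla\varphi\cdot\nabla+\tfrac12\Delta\varphi+iY\varphi+\tfrac{is}2(\p_tg^{-1})(d\varphi,d\varphi).
\end{equation}
The coefficients in \eqref{eq:EL} are evaluated at $t_0$. The differential operator $\mathcal R_{\varphi,h}$ depends smoothly on $h$ up to $h=0$, and $V$ enters it only as the summand $V(t_0+hs,y)$.

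\subsection{Gaussian wave packets}
Let $\gamma$ be a geodesic. Its \emph{worldline} is $\Gamma=\{(s,\gamma(s)):|s|\le L\}$, and we write $r(s,y)=\mathrm{dist}(y,\gamma(s))$. The next construction is classical, see \cite{Ralston}. We include it because we need to know how it depends on the coefficients.

\begin{lemma}\label{lem:packet}
Let $s_*\in(-L,L)$. There is a tempered family $U=e^{i\varphi/h}a$ with $PU\equiv0$, where the smooth amplitude $a\sim a_0+ha_1+\cdots$ is supported in an arbitrarily small neighbourhood of $\Gamma$, with the following properties.
\begin{enumerate}
\item On $\Gamma$ the phase $\varphi$ is real, $\nabla\varphi=\dot\gamma$, $\p_s\varphi=-|\dot\gamma|^2/2$ and $a_0\ne0$. On the support of $a$ we have $\Im\varphi\ge cr^2$ with $c>0$.
\item Let $J\ni s_*$ be a compact interval with $\gamma(J)\subset\Omega$. For $s\in J$, the family $U$ is determined up to a negligible error by $\gamma|_J$ and the coefficients on $(0,T)\times\Omega$.
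\item The phase does not depend on $Y$ and $V$. If $Y$ is replaced by $Y+Z$, and $V$ by any other potential, then $a_0(s,\gamma(s))$ is multiplied by $\exp\big(-i\int_{s_*}^sZ(t_0,\gamma)\cdot\dot\gamma\,ds'\big)$.
\item If only $V$ is replaced, by $V+q$, then $a_0$ is unchanged and $a_1$ becomes $a_1+\mu a_0$ near $\Gamma$. Here $\mu$ is smooth and $\mu(s,\gamma(s))=i\int_{s_*}^sq(t_0,\gamma)\,ds'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use normal coordinates $y$ centred at $\gamma(s)$, defined by a parallel frame. We require that every power of $h$ in \eqref{eq:conj} has a coefficient that vanishes to infinite order at $y=0$, and we prescribe
\[
\varphi=\dot\gamma\cdot y+\tfrac i2|y|^2,\qquad a_0=1,\qquad a_j=0\ \ (j\geq1)\qquad\text{at }s=s_*.
\]
The terms of order $0$ and $1$ in $y$ of the equation $E_\varphi=0$ hold if $\varphi=(s-s_*)|\dot\gamma|^2/2$ and $\nabla\varphi=\dot\gamma$ on $\Gamma$. The terms of order $2$ give the Riccati equation $H'+H^2+K=0$ for the Hessian $H$ of $\varphi$, where $K$ is the real symmetric curvature matrix along $\gamma$. Let $A''+KA=0$, $A(s_*)=I$, $A'(s_*)=iI$. The Wronskians $A^*A'-(A')^*A=2iI$ and $A^{\mathsf T}A'-(A')^{\mathsf T}A=0$ are constant. Hence $A$ is invertible for all $s$, and $H=A'A^{-1}$ is a symmetric solution with $\Im H=(AA^*)^{-1}>0$.

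The higher Taylor coefficients of $\varphi$ satisfy linear ordinary differential equations, which we solve recursively. The same holds for the Taylor coefficients of the amplitudes, whose equations are
\begin{equation}\label{eq:transport}
\LL_\varphi a_0=0,\qquad i\LL_\varphi a_1+\mathcal R_{\varphi,0}a_0=0,\qquad\dots
\end{equation}
We sum the series in $y$ and in $h$ by Borel's lemma and cut off near $\Gamma$. Since $r^Ne^{-cr^2/h}=O(h^{N/2})$, we get $PU\equiv0$, and different choices in the summation or the cutoff change $U$ by a negligible family. This proves (1) and (2).

On $\Gamma$, the vector field $\p_s+\nabla\varphi\cdot\nabla$ is the derivative along $\Gamma$, and $Y\varphi=Y\cdot\dot\gamma$. Thus (3) follows from the first equation in \eqref{eq:transport}. In the situation of (4), the second equation gives $i\frac{d}{ds}\mu+q=0$ along $\Gamma$.
\end{proof}

We call $U$ the \emph{packet along $\gamma$ normalized at $s_*$}. By (1) and compactness, a product of packets is negligible outside any neighbourhood of the intersection of their worldlines. In particular, it is negligible if the intersection is empty.

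\section{Linear and Nonlinear Schr\"odinger Models}\label{sec:models}

\subsection{The linear model}\label{sec:linear}
Let $S:X\to X$ be the solution operator of the problem $Pu=f$, $u|_{t=0}=0$. By Appendix \ref{app:exist}, a function $u$ that vanishes at a time $t_1$ satisfies
\begin{equation}\label{eq:energy}
\|u(t)\|_{H^m}\le C\int_{t_1}^t\|Pu(t')\|_{H^m}\,dt',\qquad t\geq t_1,
\end{equation}
whenever $u$ and $Pu$ are continuous with values in $H^m$. Consequently, on families that vanish before the window, $S$ preserves both temperedness and negligibility.

Suppose that $\gamma(s_*)\in\Oin$, and let $U$ be the packet along $\gamma$ normalized at $s_*$. Let $\eta(s)$ be a smooth function that increases from $0$ to $1$ within a short interval around $s_*$. If this interval and the support of $U$ are small, then
\begin{equation}\label{eq:source}
f=ih^{-1}\eta'U\in C_c^\infty((0,T)\times\Oin),\qquad\text{and}\qquad Sf\equiv\eta U .
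\end{equation}
The second claim follows from $P(\eta U)\equiv f$ and \eqref{eq:energy}.

Suppose instead that $\gamma(s_*)\in\Oout$, and let $U$ be the corresponding packet for $P^*$. We put
\begin{equation}\label{eq:receiver}
w=(1-\eta)U,\qquad F=-ih^{-1}\eta'U\in C_c^\infty((0,T)\times\Oout).
\end{equation}
Then $P^*w\equiv F$, and $w$ vanishes at the end of the window. If $G$ is tempered and vanishes before the window, integration by parts over the window gives
\begin{equation}\label{eq:duality}
\int (SG)\,\ol F=\int_{|s|\le L} G\,\ol w+O(h^\infty).
\end{equation}

\subsection{The nonlinear model}
Let $f_1,\dots,f_5\in C_c^\infty((0,T)\times\Oin)$ and $u_j=Sf_j$. For $j\in\{1,2,3\}$, we denote the other two elements of $\{1,2,3\}$ by $j'$ and $j''$. We define the \emph{interaction term} $G$ by
\begin{equation}\label{eq:G1}
G=\beta\sum_{j=1}^3\Big(u_j\ol u_5\,S(\beta u_{j'}u_{j''}\ol u_4)+u_j\ol u_4\,S(\beta u_{j'}u_{j''}\ol u_5)+u_{j'}u_{j''}\ol{S(\beta u_4u_5\ol u_j)}\Big)
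\end{equation}
if $k=1$, and by
\begin{equation}\label{eq:G2}
G=\beta|u_1|^{2k-4}u_1u_2u_3\ol u_4\ol u_5
\end{equation}
if $k\geq2$.

\begin{lemma}\label{lem:linearization}
The restriction of $SG$ to $(0,T)\times\Oout$ is determined by the Taylor coefficients at $\eps=0$ of the maps $\R\ni\eps\mapsto\Lambda(\eps f)$, where $f\in C_c^\infty((0,T)\times\Oin)$.
\end{lemma}

\begin{proof}
Write $u[\eps f]=\sum_N\eps^Nv_N$ and insert this in $u=\eps Sf+S(\beta|u|^{2k}u)$. We get $v_1=Sf$ and $v_{2k+1}=S(\beta|v_1|^{2k}v_1)$. If $k=1$, we also get
\[
v_5=S\big(2\beta|v_1|^2v_3+\beta v_1^2\,\ol v_3\big).
\]
Now take $f=\sum_jz_jf_j$ with $z_j\in\C$. Each $v_N$ is a polynomial in the variables $z_j,\ol z_j$, and its coefficients are known on $(0,T)\times\Oout$. If $k=1$, the coefficient of $z_1z_2z_3\ol z_4\ol z_5$ in $v_5$ is $4SG$. If $k\ge2$, the coefficient of $|z_1|^{2k-4}z_1z_2z_3\ol z_4\ol z_5$ in $v_{2k+1}$ is $SG$ times a positive number that depends only on $k$.
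\end{proof}

\begin{remark}\label{rem:transport}
A diffeomorphism $(t,x)\mapsto(t,\Phi_t(x))$ and conjugation by a function of modulus one both preserve the form of \eqref{eq:P} and \eqref{eq:NLS}. In particular, the new vector field $Y$ is again real. On a noncompact manifold they may destroy the bounds in Definition \ref{def:model}. For a model obtained in this way from an admissible one, we transport the operator $S$ and the $H^m$ norms from the admissible model. On functions supported in a fixed compact subset of $(0,T)\times M$, the transported norms are equivalent to the usual ones. All packets have such supports. Hence Sections \ref{sec:prelim}--\ref{sec:interaction} apply to these models without change.
\end{remark}

\section{Asymptotic analysis of packet interactions}\label{sec:interaction}

Conservation of momentum and energy defines the set
\[
\Sigma=\Big\{\xi=(\xi_1,\dots,\xi_6)\in(\R^n)^6:\ \sum_{j=1}^3\xi_j=\sum_{l=4}^6\xi_l,\ \ \sum_{j=1}^3|\xi_j|^2=\sum_{l=4}^6|\xi_l|^2\Big\}\setminus\{\xi_1=\dots=\xi_6\}.
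\]
We use it in tangent spaces, which we identify isometrically with $\R^n$. For $j\in\{1,2,3\}$ and $l\in\{4,5,6\}$, put
\begin{equation}\label{eq:amp}
D_{jl}=(\xi_{j'}-\xi_l)\cdot(\xi_{j''}-\xi_l),\qquad \Amp(\xi)=\sum_{j=1}^3\sum_{l=4}^6\frac1{D_{jl}} .
\end{equation}
We say that $\xi\in\Sigma$ is \emph{nondegenerate} if all nine numbers $D_{jl}$ are nonzero and $\Amp(\xi)\neq0$.

\begin{definition}[Generic experiments]
An \emph{experiment} consists of geodesics $\gamma_1,\dots,\gamma_6$ and instants $s_1,\dots,s_5<0<s_6$ such that $\gamma_j(s_j)\in\Oin$ for $j\le5$ and $\gamma_6(s_6)\in\Oout$. It is \emph{generic} if there is no $s\ne0$ at which three of the points $\gamma_1(s),\dots,\gamma_6(s)$ coincide.
\end{definition}

Given an experiment, we take $L>\max_j|s_j|$. Let $U_j=e^{i\varphi_j/h}a^{(j)}$ be the packet along $\gamma_j$ normalized at $s_j$, for the operator $P$ if $j\le5$ and for $P^*$ if $j=6$. We define $f_1,\dots,f_5$ by \eqref{eq:source} and $w,F$ by \eqref{eq:receiver}, with cutoffs whose derivatives vanish near $s=0$ and $s=\pm L$. The \emph{signal} of the experiment is
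\[
\II(h)=\int(SG)\,\ol F .
\]
By Lemma \ref{lem:linearization} it can be computed from the measurements.

To treat all powers together, we put $(\nu,p)=(2,0)$ if $k=1$, and $(\nu,p)=(1,k-2)$ if $k\geq 2$.

\begin{theorem}\label{thm:signal}
Consider a generic experiment.
\begin{enumerate}
\item If $\gamma_6(0)\ne\gamma_j(0)$ for all $j\le5$, then $\II(h)=O(h^\infty)$.
\item Suppose that $\gamma_j(0)=x$ for all $j$, and that the velocities $\xi_j=\dot\gamma_j(0)$ form a nondegenerate point of $\Sigma$. Then, as $h\to0$,
\begin{equation}\label{eq:leading}
\II(h)=Ch^\kappa e^{i\theta/h}\Big(\beta(t_0,x)^\nu\,\big|a_0^{(1)}\big|^{2p}a_0^{(1)}a_0^{(2)}a_0^{(3)}\,\ol{a_0^{(4)}a_0^{(5)}a_0^{(6)}}+o(1)\Big),
\end{equation}
with the amplitudes evaluated at $(s,y)=(0,x)$. The constants $C\ne0$ and $\kappa,\theta\in\R$ do not depend on $Y$, $V$ or $\beta$.
\item In the situation of \textup{(2)}, let $\II_q$ be the signal for a model that differs from the given one only in having the potential $V+q$. Then
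\[
\frac{\II_q(h)}{\II(h)}=1+h\big(\mu_1+\mu_2+\mu_3+\ol\mu_4+\ol\mu_5+\ol\mu_6+2p\Re\mu_1\big)+o(h),
\]
where $\mu_j=i\int_{s_j}^0q(t_0,\gamma_j)\,ds$ for $j\le5$ and $\ol\mu_6=i\int_0^{s_6}q(t_0,\gamma_6)\,ds$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:duality} it is enough to study the integral of $G\ol w$ over the window. By \eqref{eq:source} we may replace each $u_j$ by the packet $U_j$ times its cutoff.

\textbf{Proof of (1).} Each summand of $G\ol w$ is a product of $\ol w$, two incoming packets with different indices (possibly conjugated), and a tempered factor. The three worldlines have no common point with $s\neq0$ because the experiment is generic, and none with $s=0$ by assumption. Thus $G\ol w$ is negligible.

\textbf{Proof of (2).} Let first $k=1$, and consider the inner term $S(\beta u_{j'}u_{j''}\ol u_l)$, $l\in\{4,5\}$. The three worldlines meet only at $(0,x)$, and the cutoffs equal $1$ near that point. Therefore
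\[
\beta u_{j'}u_{j''}\ol u_l\equiv e^{i\psi/h}b,\qquad \psi=\varphi_{j'}+\varphi_{j''}-\ol\varphi_l,\qquad\Im\psi\ge0,
\]
where $b\sim b_0+hb_1+\cdots$ can be taken to be supported in any given neighbourhood of $(0,x)$. By Lemma \ref{lem:packet}(1),
\begin{equation}\label{eq:mismatch}
E_\psi(0,x)=\tfrac12\big(|\xi_{j'}+\xi_{j''}-\xi_l|^2-|\xi_{j'}|^2-|\xi_{j''}|^2+|\xi_l|^2\big)=D_{jl}\ne0 .
\end{equation}
We may thus assume that $E_\psi\neq0$ on the support of $b$. The equation
\[
-E_\psi c+ih\LL_\psi c+h^2\mathcal R_{\psi,h}c=b+O(h^\infty)
\]
is then solved by repeated division by $E_\psi$. This gives $c\sim c_0+hc_1+\cdots$, supported in the same neighbourhood, with
\begin{equation}\label{eq:c01}
c_0=-b_0/E_\psi,\qquad c_1=(i\LL_\psi c_0-b_1)/E_\psi .
\end{equation}
By \eqref{eq:conj} and \eqref{eq:energy},
\[
S(\beta u_{j'}u_{j''}\ol u_l)\equiv h^2e^{i\psi/h}c .
\]
The same argument applies to $S(\beta u_4u_5\ol u_j)$. Indeed, on $\Sigma$ we have
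\[
\xi_4+\xi_5-\xi_j=\xi_{j'}+\xi_{j''}-\xi_6,\qquad |\xi_4|^2+|\xi_5|^2-|\xi_j|^2=|\xi_{j'}|^2+|\xi_{j''}|^2-|\xi_6|^2,
\]
so for this term the number \eqref{eq:mismatch} is $D_{j6}$.

For $k\geq2$ there are no inner terms. In both cases we obtain, using $dt=h\,ds$ and normal coordinates $y$ at $x$,
\begin{equation}\label{eq:osc}
\II(h)=h^{2\nu-1}\int e^{i\Psi/h}\big(B_0+hB_1+O(h^2)\big)\,ds\,dy+O(h^\infty).
\end{equation}
The integrand is supported near $(0,x)$, and
\[
\Psi=\varphi_1+\varphi_2+\varphi_3-\ol\varphi_4-\ol\varphi_5-\ol\varphi_6+p(\varphi_1-\ol\varphi_1).
\]
If $k\geq2$, then $B_0(0,x)$ is the product displayed in \eqref{eq:leading}. If $k=1$, it is $-\Amp(\xi)$ times that product. This follows from \eqref{eq:G1} and \eqref{eq:c01}, because $\beta$ and the $D_{jl}$ are real.

The number $\theta=\Psi(0,x)$ is real, and the two conditions that define $\Sigma$ say that $d\Psi(0,x)=0$. Since the $\xi_j$ are not all equal, near $(0,x)$ we have
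\[
\Im\Psi\ge c\sum_j\mathrm{dist}(y,\gamma_j(s))^2\ge c'(s^2+|y|^2).
\]
We substitute $(s,y)=\sqrt h\,z$ and use dominated convergence. For every smooth $B$ supported near $(0,x)$ this gives
\begin{equation}\label{eq:gauss}
\int e^{i\Psi/h}B\,ds\,dy=h^{(n+1)/2}e^{i\theta/h}\Big(B(0,x)\int_{\R^{n+1}}e^{\frac i2\Psi''(0,x)z\cdot z}\,dz+o(1)\Big).
\end{equation}
The Gaussian integral is nonzero, since $\Im\Psi''(0,x)>0$. The phases do not depend on $Y,V,\beta$, and \eqref{eq:leading} follows.

\textbf{Proof of (3).} The potential of $P^*$ changes by $\ol q$. By Lemma \ref{lem:packet}(4), the phases and the amplitudes $a_0^{(j)}$ are unchanged, while $a_1^{(j)}(0,x)$ changes by $\mu_ja_0^{(j)}(0,x)$ for $j=1,\dots,6$. The potential does not occur in $E_\psi$ or $\LL_\psi$. Hence in \eqref{eq:c01} the term $c_0$ is unchanged, and if $b_1$ changes by a multiple of $b_0$, then $c_1$ changes by the same multiple of $c_0$. It follows that in \eqref{eq:osc} the functions $\Psi$ and $B_0$ are unchanged, and $B_1(0,x)$ changes by
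\[
\big(\mu_1+\mu_2+\mu_3+\ol\mu_4+\ol\mu_5+\ol\mu_6+2p\Re\mu_1\big)B_0(0,x).
\]
We subtract the two versions of \eqref{eq:osc} and apply \eqref{eq:gauss}.
\end{proof}

\subsection{Existence of backscattering collisions}\label{sec:backscatter}
We now show that five nearly parallel packets can emit a wave in any direction. This is the only part of the proof that needs $n\geq2$.

\begin{lemma}\label{lem:Sigma}
The set $\Sigma$ is a connected real analytic manifold, and almost every point of it is nondegenerate. Moreover, let $J\subset\{1,\dots,6\}$ have three elements, and define $\pi_J:\Sigma\to(\R^n)^3$ by $\pi_J(\xi)=(\xi_j)_{j\in J}$. Then the preimage of a null set under $\pi_J$ is a null set.
\end{lemma}

\begin{proof}
Let $\zeta=(\xi_1+\xi_2+\xi_3)/3$. A point $\xi$ belongs to $\Sigma$ exactly when $(\xi_j-\zeta)_{j\le3}$ and $(\xi_l-\zeta)_{l\ge4}$ are two vectors of the same positive length in the $2n$-dimensional space of triples with sum zero. Hence $\Sigma$ is analytically diffeomorphic to $\R^n\times(0,\infty)\times S^{2n-1}\times S^{2n-1}$.

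Let $e_1,e_2$ be orthonormal, and consider
\[
\xi=(e_1,\ e_1,\ -2e_1,\ e_2,\ e_2,\ -2e_2)\in\Sigma .
\]
Here $D_{jl}=\xi_{j'}\cdot\xi_{j''}+|\xi_l|^2$. The first summand takes the values $-2,-2,1$ and the second the values $1,1,4$. So $D_{jl}$ equals $-1$ four times, $2$ four times and $5$ once, and
\[
\Amp(\xi)=-4+2+\tfrac15\neq0 .
\]
The polynomials $\prod D_{jl}$ and $\Amp\prod D_{jl}$ therefore do not vanish identically on $\Sigma$. Since $\Sigma$ is connected, their zero sets are null.

Any three vectors that are not all equal can be placed in the slots $J$ and completed to a point of $\Sigma$ in which $(\xi_4,\xi_5,\xi_6)$ is a permutation of $(\xi_1,\xi_2,\xi_3)$. By Sard's theorem, $\pi_J$ is then a submersion at some point. By analyticity it is a submersion outside a closed null set, and the last claim follows.
\end{proof}

\begin{corollary}\label{cor:backscatter}
Let $e,e'\in\R^n$ be unit vectors and let $\mathcal N\subset\Sigma$ be a null set. There is a sequence of nondegenerate points $\xi\in\Sigma\setminus\mathcal N$ with $\xi_6\neq0$, along which
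\begin{equation}\label{eq:limit}
(\xi_1,\dots,\xi_6)\to(e,\,2e,\,6e,\,4e,\,5e,\,0),\qquad \xi_6/|\xi_6|\to e' .
\end{equation}
\end{corollary}

\begin{proof}
The limit point lies in $\Sigma$, since $1+2+6=4+5$ and $1+4+36=16+25$. At this point $\xi_1\ne\xi_2$, so the map $(\xi_1,\xi_2)\mapsto(\xi_1+\xi_2,|\xi_1|^2+|\xi_2|^2)$ is a submersion there. For small $\delta>0$ we can thus put $\xi_6=\delta e'$ and change $\xi_1,\xi_2$ by $O(\delta)$ so as to stay in $\Sigma$. By Lemma \ref{lem:Sigma}, there is a nondegenerate point of $\Sigma\setminus\mathcal N$ within distance $\delta^2$ of the resulting point. We let $\delta\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

In Sections \ref{sec:experiments}--\ref{sec:potential} the assumptions of Theorem \ref{thm:main} are in force, and $t_0\in(0,T)$ is arbitrary.

\subsection{The same experiment on two manifolds}\label{sec:experiments}
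Let $x\in M$. Suppose that the unit vectors $e,e'\in T_xM$ and the numbers $\ell,\ell'>0$ satisfy
\begin{equation}\label{eq:rays}
\exp_x(-\ell e)\in\Oin,\qquad \exp_x(\ell'e')\in\Oout .
\end{equation}
Such data exist for every $x$, by the Hopf--Rinow theorem. For $\zeta\in T_xM\setminus\{0\}$ we write $\gamma_\zeta(s)=\exp_x(s\zeta)$. The sets
\[
\mathcal C_{\mathrm{in}}=\{\zeta:\gamma_\zeta(-\ell/|\zeta|)\in\Oin\},\qquad
\mathcal C_{\mathrm{out}}=\{\zeta:\gamma_\zeta(\ell'/|\zeta|)\in\Oout\}
\]
are open cones containing $e$ and $e'$, respectively.

For $\zeta\in\mathcal C_{\mathrm{in}}$, let $\wt\gamma^{\,\mathrm{in}}_\zeta$ be the geodesic of $\wt M$ that agrees with $\gamma_\zeta$ near $s=-\ell/|\zeta|$. For $\zeta\in\mathcal C_{\mathrm{out}}$, let $\wt\gamma^{\,\mathrm{out}}_\zeta$ be the one that agrees with $\gamma_\zeta$ near $s=\ell'/|\zeta|$. Each of the three families $c_\zeta=\gamma_\zeta,\ \wt\gamma^{\,\mathrm{in}}_\zeta,\ \wt\gamma^{\,\mathrm{out}}_\zeta$ depends continuously on $\zeta$ and satisfies
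\begin{equation}\label{eq:scaling}
|\dot c_\zeta|=|\zeta|,\qquad c_{\lambda\zeta}(s)=c_\zeta(\lambda s)\quad\text{for }\lambda>0 .
\end{equation}
In particular, $c_\zeta(0)$ depends only on the direction of $\zeta$.

A point $\xi\in\mathcal C_{\mathrm{in}}^5\times\mathcal C_{\mathrm{out}}$ defines an experiment in each model. The instants are $s_j=-\ell/|\xi_j|$ for $j\le5$ and $s_6=\ell'/|\xi_6|$. The geodesics in $M$ are $\gamma_{\xi_1},\dots,\gamma_{\xi_6}$, and those in $\wt M$ are $\wt\gamma^{\,\mathrm{in}}_{\xi_1},\dots,\wt\gamma^{\,\mathrm{in}}_{\xi_5},\wt\gamma^{\,\mathrm{out}}_{\xi_6}$. We use the same cutoffs in both. By Lemma \ref{lem:packet}(2), the functions $f_j$ and $F$ of the two experiments agree up to negligible errors, and such errors change a signal by $O(h^\infty)$. Lemma \ref{lem:linearization} therefore gives
\begin{equation}\label{eq:equal}
\II(h)=\wt\II(h)+O(h^\infty).
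\end{equation}

\begin{lemma}\label{lem:generic}
There is a sequence of nondegenerate points $\xi\in\Sigma\cap(\mathcal C_{\mathrm{in}}^5\times\mathcal C_{\mathrm{out}})$ satisfying \eqref{eq:limit} for which both experiments are generic.
\end{lemma}

\begin{proof}
Fix one of the two manifolds and three of the six indices, and let $c,c',c''$ be the corresponding families of geodesics. Let $Z$ be the set of those $(\zeta,\zeta',\zeta'')$ in the product of the three cones for which
\[
c_\zeta(s)=c'_{\zeta'}(s)=c''_{\zeta''}(s)\qquad\text{for some }s\ne0 .
\]
This set is $\sigma$-compact. We claim that it is null.

Fix $\zeta',\zeta''$ with $|\zeta'|\ne|\zeta''|$. The geodesics $c'_{\zeta'}$ and $c''_{\zeta''}$ have different speeds, so the instants $s$ with $c'_{\zeta'}(s)=c''_{\zeta''}(s)$ form a discrete set. For each such $s\neq0$ and each unit vector $\omega$ in the first cone, the equation $c_\omega(\lambda s)=c'_{\zeta'}(s)$ has at most countably many solutions $\lambda>0$. By \eqref{eq:scaling}, there are thus at most countably many $\lambda$ with $(\lambda\omega,\zeta',\zeta'')\in Z$. The claim follows from Fubini's theorem, with polar coordinates in $\zeta$.

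By Lemma \ref{lem:Sigma}, the points of $\Sigma\cap(\mathcal C_{\mathrm{in}}^5\times\mathcal C_{\mathrm{out}})$ for which one of the experiments is not generic form a null set $\mathcal N$. We apply Corollary \ref{cor:backscatter}. Since the cones are open, all but finitely many terms of the resulting sequence lie in $\mathcal C_{\mathrm{in}}^5\times\mathcal C_{\mathrm{out}}$.
\end{proof}

\subsection{Source-to-solution map determines common endpoints}

\begin{proposition}\label{prop:endpoints}
Let $z\in\Oin$ and $z'\in\Oout$, and let $v\in T_z\Omega$ and $v'\in T_{z'}\Omega$ be nonzero. Then
\[
\exp_zv=\exp_{z'}v'\quad\Longleftrightarrow\quad\wt\exp_zv=\wt\exp_{z'}v' .
\]
\end{proposition}

\begin{proof}
By symmetry it is enough to prove one implication. Let $x=\exp_zv=\exp_{z'}v'$, $\ell=|v|$ and $\ell'=|v'|$. Let $e$ be the unit tangent at the endpoint of the first segment, and $-e'$ the unit tangent at the endpoint of the second. Then \eqref{eq:rays} holds, and
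\[
\wt\gamma^{\,\mathrm{in}}_e(0)=\wt\exp_zv,\qquad \wt\gamma^{\,\mathrm{out}}_{e'}(0)=\wt\exp_{z'}v' .
\]
Let $\xi$ be a term of the sequence in Lemma \ref{lem:generic}. By Theorem \ref{thm:signal}(2), and since $\beta(t_0,x)\neq0$, the signal $\II$ is not $O(h^\infty)$. By \eqref{eq:equal}, neither is $\wt\II$. Theorem \ref{thm:signal}(1), applied in $\wt M$, now shows that
\[
\wt\gamma^{\,\mathrm{out}}_{\xi_6}(0)=\wt\gamma^{\,\mathrm{in}}_{\xi_j}(0)\qquad\text{for some }j\le5 .
\]
Along the sequence, the direction of $\xi_6$ tends to $e'$ and the directions of $\xi_1,\dots,\xi_5$ all tend to $e$. Hence $\wt\gamma^{\,\mathrm{out}}_{e'}(0)=\wt\gamma^{\,\mathrm{in}}_e(0)$.
\end{proof}

\subsection{Determination of the manifold and the metric}\label{sec:metric}

\begin{proposition}\label{prop:metric}
There is a diffeomorphism $\Phi(t,x)=(t,\Phi_t(x))$ from $(0,T)\times M$ onto $(0,T)\times\wt M$ such that $\Phi_t|_\Omega=\mathrm{Id}$ and $\Phi_t^*\wt g(t)=g(t)$ for all $t$.
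\end{proposition}

\begin{proof}
Every point of $M$ is the endpoint of a nonconstant geodesic segment from $\Oin$ and of one from $\Oout$. By Proposition \ref{prop:endpoints}, the formula
\begin{equation}\label{eq:Phi}
\Phi_{t_0}(\exp_zv)=\wt\exp_zv,\qquad z\in\Omega,\quad v\in T_z\Omega\setminus\{0\},
\end{equation}
therefore defines a map $M\to\wt M$. Indeed, two segments from $\Oin$ with the same endpoint can both be compared with a single segment from $\Oout$, and conversely. Exchanging the two models gives the inverse map. Short segments inside $\Omega$ show that $\Phi_{t_0}|_\Omega=\mathrm{Id}$.

We next prove smoothness near a point $(t_0,x_0)$. The cut locus of $x_0$ has measure zero, so we can choose $z\in\Oin\setminus\{x_0\}$ outside it. Then $x_0=\exp_zv_0$, where $v_0\neq0$ and the differential of $\exp_z$ at $v_0$ is invertible. The implicit function theorem gives a smooth function $v(t,x)$ near $(t_0,x_0)$ such that
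\begin{equation}\label{eq:implicit}
\exp^{g(t)}_zv(t,x)=x .
\end{equation}
Hence $\Phi_t(x)=\exp_z^{\wt g(t)}v(t,x)$ is smooth in $(t,x)$. By symmetry, so is its inverse.

Finally, let $x\in M$ and choose data \eqref{eq:rays}. For $\zeta\in\mathcal C_{\mathrm{in}}$ and $s$ near $0$, formula \eqref{eq:Phi} gives $\Phi_{t_0}(\gamma_\zeta(s))=\wt\gamma^{\,\mathrm{in}}_\zeta(s)$. By \eqref{eq:scaling}, the quadratic forms $\Phi_{t_0}^*\wt g(t_0)$ and $g(t_0)$ agree on the open set $\mathcal C_{\mathrm{in}}\subset T_xM$. So they are equal.
\end{proof}

We replace the second model by its pullback under $\Phi$, see Remark \ref{rem:transport}. This changes nothing over $\Omega$, so \eqref{eq:equal} remains valid. From now on $\wt M=M$ and $\wt g=g$, and the two experiments of Section \ref{sec:experiments} have the same geodesics.

\subsection{Determination of the nonlinearity and the magnetic potential}
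Let $\alpha$ be the time dependent real one-form on $M$ given by $\alpha=g(\wt Y-Y,\,\cdot\,)$. It vanishes over $\Omega$.

\begin{proposition}\label{prop:magnetic}
We have $\wt\beta=\beta$ on $(0,T)\times M$. Moreover, there is a smooth function $\vartheta$ on $(0,T)\times M$ such that $|\vartheta|=1$, $d_x\vartheta=-i\vartheta\alpha$, and $\vartheta=1$ on $(0,T)\times\Omega$.
\end{proposition}

\begin{proof}
For an oriented geodesic segment $\sigma$, put $\tau(\sigma)=\exp(-i\int_\sigma\alpha(t_0))$. Fix $x$ and data \eqref{eq:rays}, and let $\xi$ be a term of the sequence in Lemma \ref{lem:generic}. Let $\sigma_j$ be the segment of $\gamma_{\xi_j}$ between the instants $s_j$ and $0$, oriented towards $x$. We compare the leading terms in \eqref{eq:equal} by means of \eqref{eq:leading} and Lemma \ref{lem:packet}(3). This gives
\[
\Big(\frac{\beta(t_0,x)}{\wt\beta(t_0,x)}\Big)^\nu=\tau(\sigma_1)\tau(\sigma_2)\tau(\sigma_3)\,\ol{\tau(\sigma_4)\tau(\sigma_5)\tau(\sigma_6)} .
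\]
The right hand side has modulus one. The ratio $\beta/\wt\beta$ is positive, because it has no zeros on the connected set $(0,T)\times M$ and equals $1$ over $\Omega$. Hence both sides equal $1$, and $\wt\beta=\beta$.

Let $\sigma_{\mathrm{in}}$ and $\sigma_{\mathrm{out}}$ be the two segments described by \eqref{eq:rays}, oriented towards $x$. Along the sequence, $\sigma_1,\dots,\sigma_5$ converge to $\sigma_{\mathrm{in}}$ and $\sigma_6$ converges to $\sigma_{\mathrm{out}}$. In the limit we get $\tau(\sigma_{\mathrm{in}})=\tau(\sigma_{\mathrm{out}})$. As in the proof of Proposition \ref{prop:metric}, it follows that $\tau(\sigma)$ has the same value for all nonconstant geodesic segments $\sigma$ from $\Omega$ to $x$. We call this value $\vartheta(t_0,x)$.

Short segments show that $\vartheta=1$ over $\Omega$, and the segments given by \eqref{eq:implicit} show that $\vartheta$ is smooth. If $\zeta\in\mathcal C_{\mathrm{in}}$, then differentiating $\vartheta(t_0,\gamma_\zeta(s))$ at $s=0$ gives $d_x\vartheta(\zeta)=-i\vartheta\alpha(\zeta)$. Both sides are linear in $\zeta$, and $\mathcal C_{\mathrm{in}}$ spans $T_xM$.
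\end{proof}

The first order spatial part of $\vartheta^{-1}\wt P\vartheta-\frac12\Delta_g$ is $i\wt Y+\vartheta^{-1}\nabla\vartheta=iY$. Therefore
\[
\vartheta^{-1}\wt P\vartheta=P+q
\]
for a smooth function $q$ that vanishes over $\Omega$. Conjugation by $\vartheta$ changes neither the nonlinearity nor the measurements. We may thus assume that $\wt P=P+q$.

\subsection{Determination of the electric potential}\label{sec:potential}

\begin{proposition}\label{prop:electric}
We have $q=0$ on $(0,T)\times M$.
\end{proposition}

\begin{proof}
Fix $x$ and data \eqref{eq:rays}, and let $\xi$ be a term of the sequence in Lemma \ref{lem:generic}. By \eqref{eq:equal} and parts (2) and (3) of Theorem \ref{thm:signal},
\[
\mu_1+\mu_2+\mu_3+\ol\mu_4+\ol\mu_5+2p\Re\mu_1=-\ol\mu_6=-\frac i{|\xi_6|}\int_0^{\ell'}q\Big(t_0,\exp_x\frac{\rho\,\xi_6}{|\xi_6|}\Big)\,d\rho .
\]
By \eqref{eq:limit}, the speeds $|\xi_1|,\dots,|\xi_5|$ have positive limits along the sequence, so the left hand side stays bounded. On the other hand $|\xi_6|\to0$. We multiply by $|\xi_6|$ and pass to the limit, which gives
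\[
\int_0^{\ell'}q(t_0,\exp_x(\rho e'))\,d\rho=0 .
\]
The point $x$ and the segment from $x$ to $\Oout$ were arbitrary. Hence, for $z'\in\Oout$ and every unit vector $v\in T_{z'}M$,
\[
\int_0^{\ell'}q(t_0,\exp_{z'}(\rho v))\,d\rho=0\qquad\text{for all }\ell'>0 .
\]
Differentiation in $\ell'$ shows that $q(t_0,\cdot)$ vanishes on the image of $\exp_{z'}$, which is all of $M$.
\end{proof}

Propositions \ref{prop:metric}, \ref{prop:magnetic} and \ref{prop:electric} together give \eqref{eq:gauge}. This proves Theorem \ref{thm:main}.

\subsection{Measurements on a single set}

\begin{proof}[Proof of Corollary \ref{cor:same}]
Let $\chi\in C_c^\infty((0,T)\times\Omega)$ be complex valued, let $\eps>0$ be small, and write $\mathcal Q(u)=\beta|u|^{2k}u$.

(1) For the source $f=\eps P\chi-\mathcal Q(\eps\chi)$ we have $u[f]=\eps\chi$. Hence $\wt u[f]=\eps\chi$ on $(0,T)\times\Omega$, and on this set
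\[
\eps(P-\wt P)\chi=\eps^{2k+1}(\beta-\wt\beta)|\chi|^{2k}\chi .
\]
Since $\eps$ and $\chi$ are arbitrary, the coefficients agree on $(0,T)\times\Omega$.

(2) The proof of Theorem \ref{thm:main} uses the data only through Lemma \ref{lem:linearization}. It is therefore enough to show that, for $f\in C_c^\infty((0,T)\times\Omega)$, the functions $u=u[\eps f]$ and $\wt u=\wt u[\eps f]$ have the same Taylor coefficients in $\eps$ on $(0,T)\times\Omega$. Suppose that they first differ at order $N$. The source
\[
f_\eps=\eps f+\eps P\chi-\mathcal Q(u+\eps\chi)+\mathcal Q(u)
\]
is small and compactly supported in $(0,T)\times\Omega$, and $u[f_\eps]=u+\eps\chi$. The function $\wt u+\eps\chi$ solves the second equation with the source obtained from $f_\eps$ by writing $\wt u$ for $u$. As $\chi(u-\wt u)=O(\eps^N)$ in $X$, the two sources differ by $O(\eps^{N+2})$ in $X$. Theorem \ref{thm:forward} gives $\wt u[f_\eps]=\wt u+\eps\chi+O(\eps^{N+2})$.

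On $(0,T)\times\Omega$ we now have $|u|^2=|\wt u|^2$ and $|u+\eps\chi|^2=|\wt u+\eps\chi|^2+O(\eps^{N+3})$. Subtracting, we find $\Re(\ol\chi(u-\wt u))=O(\eps^{N+2})$. Since $\chi$ is arbitrary, the coefficients of order $N$ agree, which is a contradiction.
\end{proof}

\appendix

\section{Non-uniqueness for the linear equation}\label{app:linear}

The example rests on the familiar fact that a one dimensional transmission coefficient does not change when the potential is translated. A related mechanism was used for the Calder\'on problem with disjoint data in \cite{DKN}.

\begin{proposition}
Let $W\in C_c^\infty((-1,1))$ be real and nonzero. For $|a|<1$ consider $P_a=i\p_t+\frac12\Delta+W(x_1-a)$ on Euclidean $\R^n$, with solution operator $S_a$. Let $\Oin=\{x_1<-2\}$ and $\Oout=\{x_1>2\}$. Then, for every $f\in X$ with compact support in $(0,T)\times\Oin$, the restriction of $S_af$ to $(0,T)\times\Oout$ is independent of $a$. No two of the operators $P_a$ are related as in \eqref{eq:gauge}.
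\end{proposition}

\begin{proof}
The solution extends to all $t>0$ and is bounded in $L^2$. We take its Fourier--Laplace transform in $t$, with dual variable $\omega$ and $\Im\omega>0$, and its Fourier transform in $(x_2,\dots,x_n)$, with dual variable $\zeta$. The equation becomes
\[
\big(\p_1^2+\lambda^2+2W(x_1-a)\big)\hat u=2\hat f,\qquad\lambda^2=2\omega-|\zeta|^2,\quad\Im\lambda>0 .
\]
Let $\psi^a_\pm$ be the solutions of the homogeneous equation that equal $e^{\pm i\lambda x_1}$ for $\pm x_1>2$. For $x_1>2$ and $y_1<-2$, the Green function is $e^{i\lambda(x_1-y_1)}$ divided by the Wronskian of $\psi^a_-$ and $\psi^a_+$. Since $\psi_\pm^a(x_1)=e^{\pm i\lambda a}\psi^0_\pm(x_1-a)$, the Wronskian is independent of $a$. This proves the first claim.

For the second claim, an isometry of $\R^n$ that fixes $\Omega$ pointwise is the identity. Comparing first order terms in \eqref{eq:gauge} then gives $d_x\vartheta=0$, so that $\vartheta=1$. Thus \eqref{eq:gauge} would force two different translates of $W$ to be equal.
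\end{proof}

\section{Existence theorems for the Schr\"odinger Cauchy problems}\label{app:exist}

Sobolev spaces are defined by the metric $g_0$ of bounded geometry from Definition \ref{def:model}. We use two known results.

First, on a manifold of bounded geometry, let $H$ be a symmetric second order operator whose principal symbol is uniformly positive and whose coefficients are bounded with all derivatives. Then $H$ is self-adjoint on the domain $H^2(M)$ and bounded below. For large $c$, the operator $(H+c)^{m/2}$ is an isomorphism $H^m(M)\to L^2(M)$. See \cite[Appendix 1]{Shubin}.

Second, we use the following case of Kato's theorem \cite{Kato}. Let $\mathcal Y\subset\mathcal H$ be a dense and continuous inclusion of Hilbert spaces. Let $A(t)$ be the sum of a skew-adjoint and a uniformly bounded operator on $\mathcal H$, and suppose that $A(t):\mathcal Y\to\mathcal H$ is bounded and norm continuous in $t$. Suppose that $Q(t):\mathcal Y\to\mathcal H$ is a $C^1$ family of isomorphisms such that $QAQ^{-1}=A+R$, with $R(t)$ bounded on $\mathcal H$ and strongly continuous. Then $\p_tu=A(t)u$ has a unique evolution operator, which is strongly continuous on both $\mathcal H$ and $\mathcal Y$.

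Write $d\mathrm{vol}_{g(t)}=\varrho^2d\mathrm{vol}_{g_0}$. Then $\varrho P\varrho^{-1}=i\p_t-H(t)+V_0$, where
\[
H(t)=-\varrho\big(\tfrac12\Delta_{g(t)}+iY+\tfrac i2\mathrm{div}_{g(t)}Y\big)\varrho^{-1}
\]
is symmetric on $L^2(M,g_0)$, and the function $V_0$ is bounded with all its derivatives. We apply Kato's theorem with $\mathcal H=L^2$, $\mathcal Y=H^m$, $A=-i(H-V_0)$ and $Q=(H+c)^{m/2}$. Its hypotheses hold because $Q$ commutes with $H$, and multiplication by $V_0$ is bounded on $L^2$ and on $H^m$. Duhamel's formula now defines the bounded operator $S:X\to X$ and gives \eqref{eq:energy}.

\begin{proof}[Proof of Theorem \ref{thm:forward}]
For $u\in X$, the problem \eqref{eq:NLS} is equivalent to
\[
u-S(\beta|u|^{2k}u)=Sf .
\]
Since $X$ is an algebra, the left hand side is a continuous real polynomial map $X\to X$. Its derivative at the origin is the identity. The analytic inverse function theorem gives a solution that depends real analytically on small $f$. Uniqueness in $X$ follows by applying \eqref{eq:energy} and Gr\"onwall's inequality to the difference of two solutions.
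\end{proof}

\end{document}
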